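\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}

\newtheorem*{theoremnn}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{On monoids containing many terms of a linear recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

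\begin{abstract}
A Lucas sequence generates an almost free monoid, because its terms have primitive divisors. No primitive divisor theorem is known for general linear recurrences. We prove that a multiplicative monoid generated by $s$ arbitrary positive integers nevertheless contains only $O(s)$ terms of a given non-degenerate recurrence of any order. This is best possible; the bounds provided by unit equations are exponential in $s$. The only recurrences for which we lose logarithmic factors are those that split into Lucas-like factors on an arithmetic progression. If the generators are primes, there is no exception: at most $O(\abs{S})$ terms are $S$-units.
\end{abstract}
\maketitle

\section{Introduction}
Let $u=(u_n)_{n\ge0}$ be a sequence of integers that satisfies a monic linear recurrence with integer coefficients. We write
\begin{equation}\label{eq:u}
  u_n=P_1(n)\alpha_1^n+\dots+P_k(n)\alpha_k^n,
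\end{equation}
where the \emph{roots} $\alpha_l$ are distinct non-zero algebraic integers and the $P_l$ are non-zero polynomials. Throughout, $u$ is \emph{non-degenerate}: $k\ge2$, and no quotient of two different roots is a root of unity. Examples are the Lucas sequences, the numbers $2^n-3$, the Cullen numbers $n2^n+1$ and the Tribonacci numbers.

The multiplicative structure of Lucas sequences is well understood. Luca and Porubsk\'y~\cite{LP} and Luca, Pomerance and Wagner~\cite{LPW} studied the group generated by their terms. Heuberger and Wagner~\cite{HW} counted the elements of the corresponding monoid and proved limit theorems for the number of factors. Their work rests on Carmichael's primitive divisor theorem~\cite{Car}, which makes all but finitely many terms multiplicatively independent. In particular, a monoid with $s$ generators contains at most $s+O(1)$ terms of a Lucas sequence.

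We ask how much of this independence survives for an arbitrary recurrence. For a multiplicative monoid $\calM$ of positive integers, set
\begin{equation*}
  N_u(\calM)=\abs[\big]{\{n\ge0\mid \abs{u_n}\in\calM\}}.
\end{equation*}
For instance, the monoid generated by $2$, $3$ and $7$ contains the Tribonacci numbers
\begin{equation*}
  1,\ 2,\ 4,\ 7,\ 24,\ 81,\ 504,\ 3136.
\end{equation*}
A primitive divisor theorem is not available even for $2^n-3$. That $N_u(\calM)$ is finite for finitely generated $\calM$ follows from a consequence of the Subspace Theorem.

\begin{theoremnn}[Evertse~\cite{Ev84}; van der Poorten and Schlickewei~\cite{PS82}]
The greatest prime factor of $u_n$ tends to infinity with $n$.
\end{theoremnn}

If $\calM$ has $s$ generators and the $P_l$ are constant, the theorem of Evertse, Schlickewei and Schmidt~\cite{ESS} on unit equations gives $N_u(\calM)\le\exp(O(s))$. More is known when the generators are primes and the terms are the first $N$ ones. Shparlinski~\cite{Shp} showed that the non-zero terms among $u_1,\dots,u_N$ have $\gg N/\log N$ prime factors in total. Murty, S\'eguin and Stewart~\cite{MSS} removed the logarithm for binary recurrences.

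Our first result restricts neither the generators nor the positions of the terms. We say that $u$ is \emph{of Lucas type} if, on some arithmetic progression,
\begin{equation*}
  u_{qn+r}=P(n)\beta^n\prod_{j}(\gamma_j^n-\theta_j),
\end{equation*}
where $P$ is a polynomial, the numbers $\beta$, $\gamma_j$, $\theta_j$ are algebraic and non-zero, and each pair $(\gamma_j,\theta_j)$ is multiplicatively dependent. Of the examples above, only the Lucas sequences are of this type. Implied constants may depend on $u$, but never on the monoid. We do not claim that they are effective.

\begin{theorem}\label{theorem:monoid}
Let $\calM$ be generated by $s\ge3$ positive integers. If $u$ is not of Lucas type, then
\begin{equation*}
  N_u(\calM)=O(s).
\end{equation*}
In every case, $N_u(\calM)=O(s(\log s)^2\log\log s)$.
\end{theorem}

\begin{remark}
The order $s$ is optimal, since we may take $s$ terms as generators. The generators need not be coprime, and $u$ may have multiple roots and no dominant root.
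\end{remark}

For prime generators, the linear bound holds for every $u$.

\begin{theorem}\label{theorem:primes}
For a non-empty finite set $S$ of primes, there are only $O(\abs S)$ indices $n$ such that all prime factors of $u_n$ lie in $S$.
\end{theorem}

Thus, for large $N$, the product of \emph{any} $N$ non-zero terms has $\gg N$ distinct prime factors. Also, only $O(y/\log y)$ terms of the whole sequence are free of prime factors above $y$.

A term in $\calM$ may owe as little as a fraction $1/s$ of its logarithm to each generator. We therefore need a form of the Subspace Theorem that stays efficient for very weak approximations.

\begin{theorem}\label{theorem:powers}
Let $0<\varepsilon<1/16$, and let $d\ge2$ be an integer coprime to $\alpha_1\cdots\alpha_k$. The indices $n\ge1$ for which $u_n$ is divisible by a power $d^e\ge\exp(\varepsilon n)$ lie in
\begin{equation*}
  O\Bigl(\log\frac1\varepsilon\,\log\log\frac1\varepsilon\Bigr)
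\end{equation*}
intervals $[2^j,2^{j+1})$, uniformly in $d$ and $\varepsilon$.
\end{theorem}

The example $u_n=2^n-1$, $d=2^h-1$ shows that $\gg\log(1/\varepsilon)$ intervals can be necessary. For comparison, the interval theorem of Evertse and Ferretti~\cite{EF}, which covers far more general inequalities, uses more than $\varepsilon^{-2}$ intervals.

The proof of Theorem~\ref{theorem:powers} follows Schmidt's method~\cite{Schmidt}, with the probabilistic count of monomials used in \cite{FW,EF}. The gain comes from confining the auxiliary polynomial to a thin band of monomials; wider bands are familiar from the proof of Ridout's theorem~\cite{Ridout}. To remove the remaining logarithms, we show that many zeros of a recurrence modulo one integer must contain a Hilbert cube, and that such a cube forces an algebraic relation.

We remark that the argument needs non-negative exponents. It does not bound the number of terms in a group of rank $s$. Nor does it give unique factorisation, which would be needed to carry the counting formula of \cite{HW} over to all recurrences.

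\section{Proof of Theorems~\ref{theorem:monoid} and \ref{theorem:primes}}\label{section:main}

In this section we assume Theorem~\ref{theorem:powers}, which is proved independently in Section~\ref{section:powers}.

Let $\Gamma$ be the group generated by the roots, and let $q$ be the order of its torsion subgroup. The sequences $(u_{qn+r})_n$, $0\le r<q$, are non-degenerate, and none is of Lucas type unless $u$ is. We may therefore assume that $\Gamma$ is torsion-free. The exponential polynomials with algebraic coefficients and roots in $\Gamma$ then form a Laurent polynomial ring $\Qbar[X][\Gamma]$.

Call $\gamma^n-\theta$ a \emph{Lucas factor} if $\gamma\in\Gamma\setminus\{1\}$ and $\theta\in\Qbar^\times$ are multiplicatively dependent. Dividing by such factors as long as possible, we obtain a factorisation
\begin{equation*}
  u_n=v_nw_n
\end{equation*}
in this ring, where $w$ is a product of Lucas factors and $v$ is divisible by none. If $u$ is not of Lucas type, then $v$ has at least two roots. All statements about $v$ below assume that it has at least two roots.

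Fix a number field $K$ and a finite set of rational primes, called \emph{bad}. Let $\calO$ be obtained from the ring of integers $\calO_K$ by inverting the bad primes. We require that the roots and non-zero coefficients of $u$, $v$ and the factors of $w$ are units of $\calO$. Lemma~\ref{lemma:cube} adds finitely many requirements of the same kind, all depending only on $u$.

For a non-zero ideal $\fa$ of $\calO$, put
\begin{equation*}
  \lambda(\fa)=\frac{\log\abs{\calO/\fa}}{[K:\Q]}.
\end{equation*}
For a list of elements or ideals, $\lambda(\dots)$ refers to the ideal they generate, that is, to their greatest common divisor. We have $\lambda(x)\le\hgt(x)$ for non-zero $x\in\calO$, where $\hgt$ is the absolute logarithmic height. For a non-zero rational integer $x$, we have $\lambda(x)=\log x^*$, where $x^*$ is the largest divisor of $x$ without bad prime factors.

We begin with two standard facts.

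\begin{lemma}\label{lemma:growth}
There are $c_0>0$ and $n_0$ such that the following holds, and likewise for $v$.
\begin{enumerate}
\item[(a)] If $\abs n\ge n_0$ and $\sum_l y_l\alpha_l^n=0$, where the $y_l\in K$ have height at most $c_0\abs n$, then all $y_l$ vanish.
\item[(b)] If $n\ge n_0$, then $u_n\ne0$ and $\lambda(u_n)\ge c_0n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $2\le j\le k$, and suppose that no non-empty subsum of $x_1,\dots,x_j\in\calO$ vanishes. By Evertse's theorem (\cite[Theorem~2]{Ev84}, see also \cite[Proposition~6.2.1]{EG}),
\begin{equation}\label{eq:evertse}
  \lambda(x_1+\dots+x_j)+\sum_i\lambda(x_i)\ge\tfrac12\hgt(x_1/x_2)-O(1).
\end{equation}
In (a), clear denominators. Each non-zero term then has $\lambda(y_l\alpha_l^n)=O(c_0\abs n)$, while the quotient of two such terms has height $\gg\abs n$ if $c_0$ is small. Take a minimal vanishing subsum of non-zero terms. It cannot have two terms, as their quotient would be $-1$. If it has more, omitting one of them contradicts \eqref{eq:evertse}.

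By (a), no subsum of \eqref{eq:u} vanishes for large $n$. Since $\lambda(P_l(n)\alpha_l^n)=O(\log n)$, part (b) follows from \eqref{eq:evertse}.
\end{proof}

The \emph{order} of an exponential polynomial such as \eqref{eq:u} is $\sum_l(1+\deg P_l)$. For the next lemma, compare \cite{PS91}.

\begin{lemma}\label{lemma:zeros}
Let $\Gamma'\subseteq K^\times$ be finitely generated and torsion-free. A non-zero exponential polynomial over $K$ of order $t$ with roots in $\Gamma'$ has $O_{\Gamma'}(t)$ integer zeros.
\end{lemma}
\begin{proof}
Choose an odd prime $p$ and an embedding $K\subseteq\Q_p$ with $\Gamma'\subseteq\Z_p^\times$. On each residue class modulo $p(p-1)$, we obtain a non-zero exponential polynomial $f$ whose roots are $1$ modulo $p^2$. With $\Delta$ the difference operator, the numbers $b_j=p^{-2j}\Delta^jf(0)$ satisfy a monic recurrence of order $t$ over $\Z_p$. After scaling, $\max_j\abs{b_j}_p=1$ is thus attained for some $j<t$.

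Expand $f(x)=\sum_jb_jp^{2j}\binom xj$ as a power series. The coefficient of $x^i$ has absolute value at most $p^{-i}$. The largest absolute value of a coefficient is at least $\max_j\abs{\Delta^jf(0)}_p\ge p^{-2(t-1)}$. By Strassmann's theorem, $f$ has at most $2t-2$ zeros.
\end{proof}

Let $t$ be the order of $u$, and set
\begin{equation}\label{eq:xi}
  \xi(n)=(n^a\alpha_l^n)_{1\le l\le k,\ 0\le a\le\deg P_l}\in\calO^t.
\end{equation}
Then $\xi(n+h)=\bM^h\xi(n)$ for a matrix $\bM\in\mathrm{GL}_t(\calO)$ with one diagonal block for each root. Moreover, $u_n=\mathbf c\,\xi(n)$ for a row vector $\mathbf c$ whose entries generate $\calO$.

\begin{lemma}\label{lemma:gap}
There is $m_0\ge2$ such that $\lambda(u_{n_1},\dots,u_{n_{m_0}})\ll W$ for any distinct integers $n_1,\dots,n_{m_0}$ in an interval of length $W$. In particular, an ideal $\fa$ with $\lambda(\fa)\ge L>0$ divides $u_n$ for only $O(1+N/L)$ indices $n\in[N,2N)$.
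\end{lemma}
\begin{proof}
For large $m_0$, the vectors $\xi(n_i-n_1)$ span $K^t$ by Lemma~\ref{lemma:zeros}. Some $t$ of them have a non-zero determinant, and its height is $O(W)$. The row $\mathbf c\,\bM^{n_1}$ maps $\xi(n_i-n_1)$ to $u_{n_i}$, and its entries generate $\calO$. By Cramer's rule, every common divisor of the $u_{n_i}$ divides the determinant.
\end{proof}

We often apply such bounds through the following pigeonhole principle.

\begin{lemma}\label{lemma:intersection}
Let $\lambda(\fb)\le B$, and let $\fa_1,\dots,\fa_J$ be divisors of $\fb$ with $\lambda(\fa_i)\ge\delta B$. If $J\ge2m/\delta$, then some $m$ of them have a common divisor $\fa$ with $\lambda(\fa)\ge\delta B/(2J^m)$.
\end{lemma}
\begin{proof}
Give each prime power $\fp^j$ dividing $\fb$ the mass $\lambda(\fp)$, and identify $\fa_i$ with the set of prime powers dividing it. Points in fewer than $m$ sets contribute at most $mB\le J\delta B/2$ to $\sum_i\lambda(\fa_i)$. The other points therefore have mass at least $\delta B/2$. They are covered by at most $J^m$ intersections of $m$ sets.
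\end{proof}

\begin{lemma}\label{lemma:fixed-ideal}
Let $Y\ge2$ and $\lambda(\fb)\le YN$. Then $\lambda(u_n,\fb)\ge N/Y$ holds for at most $Y^{O(1)}$ indices $n\in[N,2N)$.
\end{lemma}
\begin{proof}
Put $J=\lceil2m_0Y^2\rceil$. By Lemma~\ref{lemma:intersection}, any $J$ such terms include $m_0$ with a common divisor $\fa$ satisfying $\lambda(\fa)\ge N/(2YJ^{m_0})$. By Lemma~\ref{lemma:gap}, their indices span an interval of length $\gg N/(YJ^{m_0})$. So there are $O(YJ^{m_0+1})$ indices in all.
\end{proof}

Our next aim is to improve the bound $O(1+N/L)$ for the sequence $v$. The first step shows that a pattern of zeros cannot repeat approximately many times unless part of it repeats exactly. For an array of integers $n_{ia}$, we write
\begin{equation*}
  E(i,i';a,a')=n_{ia}-n_{i'a}-n_{ia'}+n_{i'a'}.
\end{equation*}

\begin{lemma}\label{lemma:array}
There are $m,A\ge2$ with the following property. Let $(n_{ia})$ be an $m\times A$ array such that
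\begin{equation*}
  0<\abs{n_{ia}-n_{i'a}}\le H,\qquad 0<\abs{E(i,i';a,a')}\le W
\end{equation*}
whenever $i\ne i'$ and $a\ne a'$. Then every common divisor $\fq$ of all $v_{n_{ia}}$ satisfies $\lambda(\fq)\ll W+\log H$.
\end{lemma}
\begin{proof}
In this proof, $t$, $\xi$ and $\bM$ are defined as in \eqref{eq:xi}, but for $v$. Let $\beta_l$ be the roots of $v$, and let $\pi_l$ be the projection onto the block of $\beta_l$.

Fix a large constant $R$. Every sufficiently large set of integers contains a \emph{lacunary} sequence $x_0,x_1,\dots$ of prescribed length, by which we mean that
\begin{equation*}
  \abs{x_{j+1}-x_0}\ge R\max(1,\abs{x_j-x_0}).
\end{equation*}
Indeed, if the set has diameter $X$, choose all but the last element by induction in a most populated subinterval of length $X/(2R)$. Then append an element farthest from $x_0$.

For $2\le b\le t$, distinct rows $i_1,\dots,i_b$ and a column $a_0$, consider the vectors
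\begin{equation}\label{eq:tensors}
  z_a=\bigotimes_{j=2}^b\xi\bigl(E(i_j,i_1;a,a_0)\bigr),\qquad 1\le a\le A.
\end{equation}
Let $\Xi\in\calO$ be the product of all non-zero minors of all these matrices $(z_a)_a$ and of all differences $n_{ia}-n_{i'a}$ with $i\ne i'$. Once $m$ and $A$ are fixed, we have $\hgt(\Xi)\ll W+\log H$.

Let $\nu$ be the valuation at a prime of $\calO$, extended to vectors by taking the minimum over the coordinates, and put $\Theta=\nu(\Xi)$. A \emph{$b$-wedge} is a product $\xi(n_{i_1a})\wedge\dots\wedge\xi(n_{i_ba})$ formed from $b$ entries of one column. We claim that, for $1\le b\le t$,
\begin{equation}\label{eq:wedge-claim}
  \text{every sufficiently large subarray has a $b$-wedge of valuation at most $2b\Theta$.}
\end{equation}
Here the required numbers of rows and columns depend only on $v$ and $b$. The case $b=t$ fixes $m$ and $A$. Since $\fq$ divides every $t$-wedge, it also gives $\fq\mid\Xi^{2t}$, which proves the lemma.

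For $b=1$, the claim holds because $\xi(n)$ has a unit coordinate. Let $b\ge2$. Colour each $(b-1)$-wedge according to whether its valuation is at most $2(b-1)\Theta$. Apply the pigeonhole principle to the columns and then Ramsey's theorem to the rows. This gives a monochromatic subarray of any prescribed size. By induction, all its $(b-1)$-wedges have valuation at most $2(b-1)\Theta$. We work inside this subarray and let $\mu$ be the least valuation of its $b$-wedges.

For two columns $a\ne a'$, the integers $n_{ia}-n_{ia'}$ are distinct. Choose $b-1+t$ rows on which they form a lacunary sequence. By Ramsey's theorem, we may keep many columns and assume that the same ordered choice works for every pair of them. Call the first $b-1$ rows $i_1,\dots,i_{b-1}$ and the other $t$ rows \emph{outer}. Let $\omega_a$ be the $(b-1)$-wedge of column $a$ in the rows $i_1,\dots,i_{b-1}$.

Fix an outer row $i_b$. We show that all but $O(1)$ columns satisfy
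\begin{equation}\label{eq:blocks}
  \nu\bigl(\omega_a\wedge\pi_l\xi(n_{i_ba})\bigr)\ge\mu-\Theta\qquad\text{for every }l.
\end{equation}
It suffices to find one such column in every sufficiently large set of columns. Choose $a_0,\dots,a_J$ from the set, where $J=t^{b-1}$, such that the integers $n_{i_ba}-n_{i_1a}$ form a lacunary sequence. The vectors \eqref{eq:tensors} lie in a space of dimension $J$. Hence some $z_{a_r}$ with $r\ge1$ lies in the span $V$ of its predecessors.

Put $x=E(i_b,i_1;a_r,a_0)$. Then $\abs x\ge R$. By the two lacunary choices, every other argument of $\xi$ in $z_{a_0},\dots,z_{a_r}$ has absolute value at most $\abs x/R$. So $V$ is defined by linear forms $\varphi$ whose coefficients have height $O(\abs x/R)$. Letting $\pi_l$ act on the last tensor factor, we have
\begin{equation*}
  \varphi(\pi_lz_{a_r})=y_l\beta_l^x,\qquad \hgt(y_l)\ll\abs x/R+\log\abs x.
\end{equation*}
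These numbers sum to zero. For large $R$, they all vanish by Lemma~\ref{lemma:growth}(a). Thus $\pi_lz_{a_r}\in V$. By Cramer's rule, $\Xi\pi_lz_{a_r}$ is an $\calO$-linear combination of $z_{a_0},\dots,z_{a_{r-1}}$.

Set $h_j=n_{i_ja_0}-n_{i_1a_0}$, and consider the $\calO$-linear map
\begin{equation*}
  x_2\otimes\dots\otimes x_b\mapsto\xi(0)\wedge\bM^{h_2}x_2\wedge\dots\wedge\bM^{h_b}x_b.
\end{equation*}
Up to the action of $\bM^{-n_{i_1a}}$, which preserves valuations, it sends $z_a$ to $\omega_a\wedge\xi(n_{i_ba})$ and $\pi_lz_a$ to $\omega_a\wedge\pi_l\xi(n_{i_ba})$. This proves \eqref{eq:blocks} for $a=a_r$.

We can now choose a column $a$ satisfying \eqref{eq:blocks} for all $t$ outer rows. The non-zero block of $\pi_l\xi(n)$ is $\beta_l^n(1,n,n^2,\dots)$, and the Vandermonde determinants of the entries of the column divide $\Xi$. Hence $\nu(\omega_a\wedge\mathbf e)\ge\mu-2\Theta$ for every standard basis vector $\mathbf e$. As $b-1<t$, every coordinate of $\omega_a$ occurs, up to sign, in one of these products. Therefore
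\begin{equation*}
  \mu-2\Theta\le\nu(\omega_a)\le2(b-1)\Theta,
\end{equation*}
which proves \eqref{eq:wedge-claim}.
\end{proof}

Exact repetitions will lead to a Hilbert cube of zeros. Here we use that $v$ has no Lucas factor.

\begin{lemma}\label{lemma:cube}
For a suitable choice of $K$ and the bad primes, there are an integer $r$ and a finite set $\mathcal P$ of multiplicatively independent pairs of units of $\calO$ with the following property. Let $h_1,\dots,h_r$ be positive integers, and suppose that a non-zero ideal $\fq$ divides $v_{n+\sum_{i\in I}h_i}$ for every $I\subseteq\{1,\dots,r\}$. Then
\begin{equation*}
  \lambda(\fq)\ll\sum_{i=1}^r\Bigl(\log h_i+\sum_{(\gamma,\theta)\in\mathcal P}\lambda(\fq,\gamma^{h_i}-1,\theta^{h_i}-1)\Bigr).
\end{equation*}
\end{lemma}
\begin{proof}
Write $v_n=\sum_lR_l(n)\beta_l^n$, and let $t$ be its order. Let $r$ be $t$ times the number of partitions of the set of roots. For $y$ in the torus $\mathrm{Hom}(\Gamma,\Qbar^\times)$, put $f(x,y)=\sum_lR_l(x)y(\beta_l)$. Consider the system
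\begin{equation}\label{eq:cube}
  f\Bigl(x+\sum_{i\in I}\eta_i,\ y\prod_{i\in I}z_i\Bigr)=0\qquad(I\subseteq\{1,\dots,r\}).
\end{equation}
We claim that each solution satisfies one of the conditions
\begin{equation}\label{eq:alternatives}
  \eta_i=0;\qquad z_i(\gamma)=z_i(\theta)=1;\qquad z_i(\gamma)=1\text{ and }y(\gamma)=\theta
\end{equation}
for some $i$ and some pair $(\gamma,\theta)$ from a fixed finite set of independent pairs.

Suppose that no $\eta_i$ vanishes. Each $z_i$ partitions the roots according to the values $z_i(\beta_l)$. We may assume that $z_1,\dots,z_t$ give the same partition. For a class $C$, let $z_i(C)$ be the common value, and put $f_C(X)=\sum_{l\in C}R_l(X)y(\beta_l)$. Then
\begin{equation*}
  \sum_Cf_C\Bigl(x+\sum_{i\in I}\eta_i\Bigr)\prod_{i\in I}z_i(C)=0\qquad(I\subseteq\{1,\dots,t\}).
\end{equation*}
Assume that $f_{C_0}\ne0$. For $t\notin I$, subtract $z_t(C_0)$ times the equation for $I$ from the equation for $I\cup\{t\}$. We obtain a system of the same form with $t-1$ indices, in which $f_C$ has become
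\begin{equation*}
  z_t(C)f_C(X+\eta_t)-z_t(C_0)f_C(X).
\end{equation*}
This lowers $\sum_{f_C\ne0}(1+\deg f_C)$ by exactly one. After at most $t-1$ such steps, a single non-zero constant remains, and the equation for $I=\emptyset$ fails. Hence all $f_C$ vanish.

In particular, no class is a singleton. The quotients of roots within the classes thus generate a non-trivial subgroup of $\Gamma$, on which $z_1$ is trivial. If it has rank at least two, the second condition in \eqref{eq:alternatives} holds for two independent quotients. Otherwise, it has a generator $\gamma$, and we put $\theta=y(\gamma)$. The vanishing of all $f_C$ says that $\gamma^n-\theta$ divides $v$. There are only finitely many such pairs, and they are independent since $v$ has no Lucas factor. This proves the claim.

Each condition in \eqref{eq:alternatives} defines an ideal with one or two generators. By the Nullstellensatz, a power of the product of these ideals lies in the ideal generated by \eqref{eq:cube}. Choose $K$ and the bad primes so that this inclusion holds over $\calO$ and all $\gamma$, $\theta$ are units. Now substitute $x=n$ and $\eta_i=h_i$, and let $y$ and $z_i$ be the $n$th and $h_i$th power maps. The ideal $(\gamma^h-1,\gamma^n-\theta)$ contains $\theta^h-1$. Hence $\fq$ divides a fixed power of the product of the $h_i$ and the ideals $(\gamma^{h_i}-1,\theta^{h_i}-1)$, which gives the assertion.
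\end{proof}

We combine the last two lemmata by the iteration familiar from Szemer\'edi's cube lemma.

\begin{lemma}\label{lemma:dichotomy}
For $0<\delta\le1$, there are positive constants $c$, $C$, $T_0$ with the following property. Let $Q$ be a positive integer without bad prime factors, let $L\le\log Q<2L$ and $T_0\le T\le\exp(cL)$, and put $H=T^CL$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] Every interval of length $H$ contains fewer than $H/(TL)$ integers $n$ with $\lambda(Q,v_n)\ge\delta L$.
\item[(b)] We have $\lambda(Q,\gamma^h-1,\theta^h-1)\ge cL$ for some $(\gamma,\theta)\in\mathcal P$ and $1\le h\le H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $m$ and $A$ from Lemma~\ref{lemma:array} and $r$ from Lemma~\ref{lemma:cube}, and put $C=2(m+1)^r$. Constants in this proof may depend on $\delta$. By choosing first $c$ small and then $T_0$ large, we can make $(\log H)/L$ as small as we wish.

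Suppose that (a) fails for some interval. Let $Z$ be a subset of this interval with $\abs Z\ge H/(T'L)$, where $T\le T'\le T^{C/2}$. Suppose also that we are given ideals $\fq_n\mid(Q,v_n)$ with $\lambda(\fq_n)\gg L$ for $n\in Z$. We claim that there are $1\le h\le H$ and $Z'\subseteq Z\cap(Z-h)$ such that
\begin{equation}\label{eq:popular}
  \abs{Z'}\ge\frac{H}{(T')^{m+1}L},\qquad \lambda(\fq_n,\fq_{n+h})\gg L\quad(n\in Z').
\end{equation}

Cut $Z$ into blocks of $J_1$ consecutive elements, where $J_1$ is a large constant. The diameters of the blocks sum to at most $H$, so $\gg\abs Z$ blocks have diameter $O(T'L)$. By Lemma~\ref{lemma:intersection}, each of these contains a tuple $n_1<\dots<n_m$ with $\lambda(\fq_{n_1},\dots,\fq_{n_m})\gg L$; we fix one such tuple in each block. The same lemma gives constants $J_2$ and $\delta_2>0$ such that any $J_2$ tuples include $A$ whose ideals all have a common divisor $\fq$ with $\lambda(\fq)\ge\delta_2L$.

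For a small constant $\eta$, classify the tuples by the integers $\lfloor(n_i-n_1)/(\eta L)\rfloor$. Some class contains $\gg\abs Z/(T')^{m-1}$ tuples. Call two tuples \emph{linked} if $n_i-n_j=n_i'-n_j'$ for some $i\ne j$. Any $A$ pairwise unlinked tuples in the class are the columns of an array as in Lemma~\ref{lemma:array}, with $W=2\eta L$. Their common divisors satisfy $\lambda(\fq)\ll\eta L+\log H$, and hence $\lambda(\fq)<\delta_2L$.

So a maximal family of pairwise unlinked tuples in the class has fewer than $J_2$ members. Every tuple in the class shares a difference with one of them. Some $h>0$ is therefore a difference in $\gg\abs Z/(T')^{m-1}$ disjoint tuples. For large $T_0$, this proves \eqref{eq:popular}.

Start with $T'=T$ and $\fq_n=(Q,v_n)$, and apply the claim $r$ times, each time replacing $\fq_n$ by $(\fq_n,\fq_{n+h})$. We obtain a divisor $\fq$ of $Q$ with $\lambda(\fq)\gg L$ that satisfies the hypothesis of Lemma~\ref{lemma:cube}, with all $h_i\le H$. As $(\log H)/L$ is small, (b) follows.
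\end{proof}

Alternative (b) involves the greatest common divisors studied by Bugeaud, Corvaja and Zannier~\cite{BCZ}. We cannot exclude it for each $h$, but a single small ideal accounts for all its occurrences.

\begin{lemma}\label{lemma:lcm}
Let $(\gamma,\theta)\in\mathcal P$ and $\fg_h=(\gamma^h-1,\theta^h-1)$. For $L>0$ and $Y\ge1$, there is a non-zero ideal $\fG$ with $\lambda(\fG)\ll Y^5L$ such that
\begin{equation*}
  \lambda(\fg_h,\fG)\ge\lambda(\fg_h)-L\qquad(1\le h\le YL).
\end{equation*}
\end{lemma}
\begin{proof}
Start with $\fG=\calO$. As long as some $h$ violates the inequality, select it and replace $\fG$ by its least common multiple with $\fg_h$. Each step increases $\lambda(\fG)$ by more than $L$. Omitting earlier steps can only enlarge this increase. Thus the least common multiple $\fa$ of any $j$ selected ideals has $\lambda(\fa)\ge jL$. Since $\lambda(\fg_h)\ll YL$, it suffices to show that $O(Y^4)$ values are selected.

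Let $C_1$ be a large constant, $B=\lceil C_1Y\rceil$ and $W=L/(C_1B)$. We cover $[1,YL]$ by $O(Y^2)$ intervals of length $W$ and show that each contains $O(B^2)$ selected values. We may assume that $W\ge1$. Let $h_0$ be a selected value in the interval, and put
\begin{equation*}
  z(x)=(\gamma^{ax}\theta^{bx})_{0\le a,b<B}.
\end{equation*}
If the interval contains more than a sufficiently large multiple of $B^2$ selected values, Lemma~\ref{lemma:zeros} gives $B^2$ of them for which the vectors $z(h-h_0)$ form a basis. Replacing a suitable one by $z(-h_0)$, we obtain another basis, with determinant $\Delta\ne0$. As $z(h-h_0)\equiv z(-h_0)\pmod{\fg_h}$, this determinant is divisible by $B^2-1$ of the selected ideals. Hence
\begin{equation*}
  (B^2-1)L\le\hgt(\Delta)\ll B^3W+BYL\le2B^2L/C_1,
\end{equation*}
with an implied constant independent of $C_1$. This is impossible for large $C_1$.
\end{proof}

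We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{theorem:monoid}]
Replace each generator $d$ by $d^*$, and delete repetitions and the number $1$. For each $n$ with $\abs{u_n}\in\calM$, fix a factorisation $u_n^*=\prod_dd^{e}$. We count these indices in the intervals $[N,2N)$, where $N$ is a power of two that we may assume to be large. By Lemma~\ref{lemma:growth}, we have $c_0N\le\log u_n^*\ll N$.

Say that a factor $d^e$ has \emph{level} $i\in\Z$ if $L\le e\log d<2L$ for $L=2^{-i}N$. The levels are bounded below. Let $Q$ be the least power of $d$ with $\log Q\ge L$, so that $Q\mid d^e\mid Q^2$. Let $s(N,i)$ be the number of generators that occur at level $i$ for some $n\in[N,2N)$. Theorem~\ref{theorem:powers} gives
\begin{equation}\label{eq:scales}
  \sum_Ns(N,i)\ll s\,(\abs i+2)\log(\abs i+2).
\end{equation}

By Lemma~\ref{lemma:gap}, applied to $Q$, each generator occurs at level $i$ for $O(2^i)$ indices in $[N,2N)$. So the logarithms of all factors of level $i$ in this interval sum to $O(Ns(N,i))$. For a single index, the factors with $2^i\ge4s/c_0$ contribute at most $c_0N/2$ to $\log u_n^*$. The number of indices in $[N,2N)$ is therefore
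\begin{equation*}
  \ll\sum_{2^i<4s/c_0}s(N,i).
\end{equation*}
Summing over $N$ with \eqref{eq:scales}, we obtain the general bound $O(s(\log s)^2\log\log s)$.

Now suppose that $v$ has at least two roots. For a small constant $\delta>0$, call a factor \emph{relevant} if $L\ge\frac14\log N$ and $\lambda(Q,v_n)\ge\delta L$. Factors with $L<\frac14\log N$ are smaller than $\sqrt N$, so there are at most $\sqrt N$ of them. Let $r_i(n)$ be the number of relevant factors of level $i$. As $v_n$ divides $u_n$ in $\calO$, we have
\begin{equation*}
  c_0N\le\lambda(v_n)\le\sum_d\lambda(d^e,v_n)\le\sqrt N\log N+2\delta\log u_n^*+2N\sum_i2^{-i}r_i(n).
\end{equation*}
If $\delta$ is small enough, there is thus a constant $c_1>0$ such that each index satisfies
\begin{equation}\label{eq:many-factors}
  r_i(n)\ge\frac{2c_12^i}{1+i^2}
\end{equation}
for some $i$. We show that, for a constant $\kappa>0$, the number of $n\in[N,2N)$ satisfying \eqref{eq:many-factors} for a given $i$ is
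\begin{equation}\label{eq:level-count}
  \ll(1+i^2)2^{-\kappa i}s(N,i).
\end{equation}
Summing \eqref{eq:level-count} over $N$ by \eqref{eq:scales}, and then over $i$, gives the bound $O(s)$.

For bounded $i$, \eqref{eq:level-count} follows from Lemma~\ref{lemma:gap}. Let $i$ be large, and put $T=2^{\kappa i}$. We may assume that $L\ge\frac14\log N$, so $T\le N^\kappa\le\exp(4\kappa L)$. For small $\kappa$, Lemma~\ref{lemma:dichotomy} applies, and $H=T^CL\le N$. Call a generator at this level \emph{ordinary} if its power $Q$ satisfies (a), and \emph{special} otherwise. An index satisfying \eqref{eq:many-factors} has at least $R=\lceil c_12^i/(1+i^2)\rceil$ relevant factors of one of the two kinds.

An ordinary generator gives a relevant factor for $O(2^i/T)$ indices. Hence only $O(i^2s(N,i)/T)$ indices have $R$ relevant ordinary factors.

To treat the special generators, apply Lemma~\ref{lemma:lcm} with $cL/2$ in place of $L$ and $Y=2T^C/c$. Let $\fG$ be the product of the resulting ideals over $\mathcal P$. Then $\lambda(\fG)\ll T^{5C}L$, and $\lambda(Q,\fG)\ge cL/2$ for every special generator. If $n$ has $R$ special factors, the product of the corresponding ideals $(Q,\fG)$ divides both $u_n$ and $\fG^R$. Thus
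\begin{equation*}
  \lambda(u_n,\fG^R)\gg N/i^2,\qquad \lambda(\fG^R)\ll T^{5C}N.
\end{equation*}
By Lemma~\ref{lemma:fixed-ideal} with $Y=T^{5C+1}$, there are at most $T^{C'}$ such indices, where $C'$ does not depend on $\kappa$. If there is one at all, then $s(N,i)\ge R\gg2^i/i^2$. Choosing $\kappa\le1/(C'+1)$, we obtain
\begin{equation*}
  T^{C'}\le2^i/T\ll i^2s(N,i)/T.
\end{equation*}
This proves \eqref{eq:level-count}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:primes}]
If $v$ has at least two roots, the preceding proof applies. Otherwise, $u$ has a Lucas factor $\gamma^n-\theta$. As $\gamma$ is not a root of unity, we have $\theta^a=\gamma^b$ with $a>0$. Write an $a$th root of $\gamma$ as $A/B$, with coprime algebraic integers $A$ and $B$ in a finite extension $K'$ of $K$. Then $\zeta=\theta(A/B)^{-b}$ is a root of unity. Up to bad primes,
\begin{equation*}
  A^{an-b}-\zeta B^{an-b}
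\end{equation*}
divides $u_n$. By a theorem of Schinzel~\cite{Schinzel}, for all large $j$ the number $A^j-\zeta B^j$ has a prime ideal factor that divides no earlier number of this form. So all but finitely many of the indices in question give distinct prime ideals of $K'$ above $S$. There are at most $[K':\Q]\abs S$ such ideals.
\end{proof}

\section{Proof of Theorem~\ref{theorem:powers}: Powers of a Single Integer}\label{section:powers}

Let $K$ contain the roots and coefficients in \eqref{eq:u}, and put $D=[K:\Q]$. The letter $\tau$ runs over the embeddings of $K$ into $\mathbb C$. For a vector $y$ over $K$, we set $\norm y=\max_{\tau,i}\abs{\tau y_i}$.

We use Evertse's form of Roth's lemma. In it, $\hgt_2$ denotes the logarithmic projective height of a coefficient vector, with Euclidean norms at the infinite places. The height of a hyperplane is that of its equation.

\begin{theoremnn}[{Evertse~\cite{Ev96}; see \cite[Proposition~12.1]{EF}}]
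Let $m,M\ge2$ and $0<\sigma\le1$, and let $r_1,\dots,r_m$ be positive integers with $r_h/r_{h+1}\ge2m^2/\sigma$. Let $F\ne0$ be a polynomial over $\Qbar$ in $m$ blocks of $M$ variables, homogeneous of degree $r_h$ in block $h$. Let $V_1,\dots,V_m$ be hyperplanes in $\Qbar^M$ with
\begin{equation}\label{eq:roth}
  r_h\hgt_2(V_h)\ge(M-1)(3m^2/\sigma)^m\bigl(r_1+\dots+r_m+\hgt_2(F)\bigr).
\end{equation}
Then some partial derivative of $F$, of order $i_h$ in block $h$ with $\sum_hi_h/r_h\le2m\sigma$, does not vanish identically on $V_1\times\dots\times V_m$.
\end{theoremnn}

We also need a version of Davenport's lemma (cf.~\cite{Schmidt}) over $\calO_K$.

\begin{lemma}\label{lemma:davenport}
Let $z_1,\dots,z_M$ be a basis of $K^M$ with $\norm{z_j}\le B_j$, where $B_1\le\dots\le B_M$. There are vectors $z_j'\in z_j+\sum_{i<j}\calO_Kz_i$ and, for each $\tau$, an ordering of the coordinates such that the $i$th coordinate of $\tau z_j'$ is $O(B_{\min(i,j)})$. The constant depends only on $K$ and $M$.
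\end{lemma}
\begin{proof}
Take one embedding $\tau$ for each infinite place, and let $E_j^\tau$ be the span of $\tau z_1,\dots,\tau z_j$ over the completion $K_\tau$. We order the coordinates so that, for every $j$, each vector of $E_j^\tau$ is bounded by a constant times the maximum of its first $j$ coordinates. This is done by descending induction. The projection of $E_{j-1}^\tau$ to the first $j$ coordinates is a hyperplane, and we put in position $j$ a coordinate with largest coefficient in its equation.

Start with $x=z_j$, and let $i$ descend from $j-1$ to $1$. Assume that the first $i+1$ coordinates of each $\tau x$ are $O(B_{i+1})$. Let $x^\tau\in E_i^\tau$ have the same first $i$ coordinates as $\tau x$; then $x^\tau=O(B_{i+1})$. As $\calO_K$ is a lattice in $\prod_\tau K_\tau$, there is $x'\in\calO_Kz_1+\dots+\calO_Kz_i$ with $\tau x'-x^\tau=O(B_i)$ for all $\tau$. Replace $x$ by $x-x'$. The first $i$ coordinates become $O(B_i)$, and the others change by $O(B_{i+1})$. The final vector is $z_j'$.
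\end{proof}

For $1\le b<k$, we index the coordinates of $\bigwedge^bK^k$ by the $b$-element subsets $I$ of $\{1,\dots,k\}$, and we put $\alpha_I=\prod_{l\in I}\alpha_l$. Fix a matrix in $\mathrm{GL}_k(\Z)$ with first row $(1,\dots,1)$, and let $U$ be its $b$th exterior power. The next lemma attaches a hyperplane to each index under consideration.

\begin{lemma}\label{lemma:hyperplane}
Let $\varepsilon$ be sufficiently small and $n\ge\varepsilon^{-3}$. Suppose that $d^e\mid u_n$, with $d$ as in Theorem~\ref{theorem:powers}, and that $q=e\log d$ lies in $[\varepsilon n,2\varepsilon n]$. Then there is $1\le b<k$ such that, with $M=\binom kb$ and $\delta=1/(k^2M)$, there are vectors $z_1,\dots,z_{M-1}\in\calO_K^M$ and numbers $\rho_{\tau,I}\in[0,3\varepsilon n]$ with the following properties.
\begin{enumerate}
\item[(a)] The vectors $x_i=(\alpha_I^nz_{i,I})_I$ span a hyperplane of height $\gg n$.
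\item[(b)] The coordinates of $Ux_i$ with $1\in I$ are divisible by $d^e$.
\item[(c)] For every $\tau$, we have $\abs{\tau z_{i,I}}\ll\exp(\rho_{\tau,I})$ and
\begin{equation*}
  \frac1M\sum_I\rho_{\tau,I}\le\Bigl(\frac bk-\delta\Bigr)q+O(1).
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
The module
\begin{equation*}
  \Lambda=\Bigl\{y\in\calO_K^k\Bigm|\sum_l\alpha_l^ny_l\equiv0\pmod{d^e}\Bigr\}
\end{equation*}
has index $d^{eD}$ in $\calO_K^k$. Choose $y^{(1)},\dots,y^{(k)}$ successively as shortest vectors of $\Lambda$ outside the $K$-span of their predecessors. Put $\mu_i=\log\norm{y^{(i)}}$, so that $0\le\mu_1\le\dots\le\mu_k$.

The norm of $y^{(i)}$ is at most the successive minimum of index $(i-1)D+1$ of the $\Z$-lattice $\Lambda$. Minkowski's second theorem thus gives $\sum_i\mu_i\le q+O(1)$. On the other hand, the determinant of these vectors is a non-zero multiple of $d^e$, so $\sum_i\mu_i\ge q-O(1)$.

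A fixed multiple $y^*$ of $(P_1(n),\dots,P_k(n))$ lies in $\Lambda$. It has no zero coordinate, and $\mu_1\le\log\norm{y^*}\ll\log n$. Since $q\ge n^{2/3}$ and $n$ is large, there is $1\le j<k$ with
\begin{equation}\label{eq:minima-gap}
  \mu_{j+1}-\mu_j\ge q/k^2.
\end{equation}
The vector $y^*$ is shorter than $y^{(j+1)}$, so it lies in the span of $y^{(1)},\dots,y^{(j)}$. This span is therefore not a coordinate subspace.

Put $\omega=y^{(1)}\wedge\dots\wedge y^{(j)}$ and $\omega'=(\alpha_I^n\omega_I)_I$. The reduced echelon form of the span shows that $\omega$ has two non-zero coordinates whose index sets differ by a single exchange. Their quotient has height at most $q+O(1)$. In $\omega'$, this quotient is multiplied by $(\alpha_l/\alpha_{l'})^n$ for some $l\ne l'$. By non-degeneracy, $\hgt_2(\omega')\gg n$ if $\varepsilon$ is small.

Let $b=k-j$. The $M$ products $\bigwedge_{i\in I}y^{(i)}$ have norm $\ll\exp(\sum_{i\in I}\mu_i)$. Order them so that these exponents are $\rho_1\le\dots\le\rho_M$. The mean of the exponents is $bq/k+O(1)$. The last product belongs to $I=\{j+1,\dots,k\}$, and $\rho_M-\rho_{M-1}\ge q/k^2$ by \eqref{eq:minima-gap}. The other products span the hyperplane $\omega\wedge z=0$.

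Apply Lemma~\ref{lemma:davenport}, and let $z_1,\dots,z_{M-1}$ be the first $M-1$ vectors obtained. If $I$ is in position $i$ for the embedding $\tau$, set $\rho_{\tau,I}=\rho_{\min(i,M-1)}$. This gives (c). The $x_i$ span the hyperplane $\omega'\wedge x=0$, which gives (a). Finally, $Ux_i$ is an $\calO_K$-linear combination of exterior products of integral vectors whose first coordinates are divisible by $d^e$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:powers}]
We may assume that $\varepsilon$ is small, and we discard the finitely many zeros of $u$. Put $m=\lceil C_1\log(1/\varepsilon)\rceil$, where $C_1$ and then $C_2$ will be chosen large. The smallest index under consideration is $\gg\log d$. At the cost of $O(m\log m)$ dyadic intervals, we may therefore consider only indices with
\begin{equation*}
  n\ge\exp(C_2m\log m)\ge\varepsilon^{-3}\qquad\text{and}\qquad\varepsilon n\ge\log d.
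\end{equation*}
For these, we can decrease $e$ so that Lemma~\ref{lemma:hyperplane} applies. It suffices to treat the indices with a fixed value of $b$, and hence of $M$ and $\delta$. Put $\sigma=\delta/32$. If they are not covered by $O(m\log m)$ dyadic intervals, they include $n_1,\dots,n_m$ with $n_{h+1}/n_h\ge2m^2/\sigma$. We show that this is impossible. The data of Lemma~\ref{lemma:hyperplane} for $n_h$ carry an additional index $h$.

Let $R$ be a common multiple of the $n_h$, and put
\begin{equation*}
  r_h=R/n_h,\qquad B=\sum_hr_hq_h\ge m\varepsilon R,\qquad r=\sum_hr_h\le\varepsilon^2B.
\end{equation*}
Consider a uniformly random monomial $\prod X_{h,I}^{a_{h,I}}$ of degree $r_h$ in the block $X_h$ for each $h$. The blocks are independent, and $a_{h,I}$ has mean $r_h/M$ by symmetry. Consider the inequalities
\begin{align}
  \sum_{h}\sum_Ia_{h,I}\rho_{h,\tau,I}&\le\Bigl(\frac bk-\frac{3\delta}4\Bigr)B,\label{eq:small}\\
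  \sum_hq_h\sum_{I\ni1}a_{h,I}&\ge\Bigl(\frac bk-\frac\delta8\Bigr)B.\label{eq:divisible}
\end{align}
The left-hand side of \eqref{eq:small} has mean at most $(b/k-7\delta/8)B$, and that of \eqref{eq:divisible} has mean $bB/k$. In both sums, each block contributes a number in $[0,3\varepsilon R]$. By Hoeffding's inequality~\cite{Hoeffding}, each of these $D+1$ inequalities fails with probability at most $\exp(-\delta^2m/288)$.

Attach to each monomial the weight vector $\mathbf w\in[0,mR]^k$ with coordinates
\begin{equation*}
  \mathbf w_l=\sum_hn_h\sum_{I\ni l}a_{h,I}.
\end{equation*}
Cover $[0,mR]^k$ by at most $(2m/\varepsilon)^k$ cubes of side $\varepsilon R$. For one of these cubes, a proportion at least $\frac12(\varepsilon/2m)^k$ of all monomials have their weight in the cube and satisfy \eqref{eq:small} for every $\tau$. Call these monomials \emph{admissible}. For large $C_1$, we have
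\begin{equation*}
  \tfrac12(\varepsilon/2m)^k\ge2\exp(-\delta^2m/288).
\end{equation*}

We seek a linear combination $F$ of admissible monomials which, when written in the variables $X_h'=UX_h$, contains only monomials satisfying \eqref{eq:divisible}. This is a linear system with at least twice as many unknowns as equations. The number of unknowns and the integer coefficients are at most $\exp(O(r))$. Siegel's lemma gives a non-zero solution $F$ with integer coefficients of size at most $\exp(O(r))$.

Let $V_h$ be the hyperplane from Lemma~\ref{lemma:hyperplane}(a). Then $r_h\hgt_2(V_h)\gg R$, while $r+\hgt_2(F)\ll mR/n_1$. So \eqref{eq:roth} holds if $C_2$ is large. Let $F_1$ be the derivative supplied by Roth's lemma, divided by the usual factorials. Its coefficients are integers of size at most $\exp(O(r))$. Substitute
\begin{equation*}
  X_{h,I}=\alpha_I^{n_h}\sum_{i<M}z_{h,i,I}Y_{h,i}
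\end{equation*}
into $F_1$. The result is a non-zero polynomial in the $Y_{h,i}$. Let $\Delta\in\calO_K$ be one of its non-zero coefficients.

In the variables $X_h'$, differentiation lowers the left-hand side of \eqref{eq:divisible} by at most
\begin{equation*}
  \sum_hq_hi_h\le2\varepsilon R\cdot2m\sigma\le\delta B/8.
\end{equation*}
By Lemma~\ref{lemma:hyperplane}(b), $\Delta$ is therefore divisible by a power $d^E$ with
\begin{equation}\label{eq:lower}
  E\log d\ge\Bigl(\frac bk-\frac\delta4\Bigr)B.
\end{equation}

In the variables $X_h$, differentiation preserves \eqref{eq:small} and translates all weight vectors by the same amount. So the weights occurring in $F_1$ still lie in a cube of side $\varepsilon R$. Let $\mathbf w^0$ be their coordinatewise minimum. Under the substitution, a monomial of weight $\mathbf w$ acquires the factor $\prod_l\alpha_l^{\mathbf w_l}$. Hence
\begin{equation*}
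  \Delta'=\Delta\prod_l\alpha_l^{-\mathbf w^0_l}
\end{equation*}
is a non-zero algebraic integer. By \eqref{eq:small} and Lemma~\ref{lemma:hyperplane}(c),
\begin{equation}\label{eq:upper}
  \log\norm{\Delta'}\le\Bigl(\frac bk-\frac{3\delta}4\Bigr)B+O(\varepsilon R+r).
\end{equation}
Since $d$ is coprime to the roots, $d^E$ also divides $\Delta'$, and so $\norm{\Delta'}\ge d^E$. Comparing \eqref{eq:lower} with \eqref{eq:upper} gives
\begin{equation*}
  \frac{\delta B}2\ll\varepsilon R+r\le\Bigl(\frac1m+\varepsilon^2\Bigr)B.
\end{equation*}
This is false for small $\varepsilon$, which completes the proof.
\end{proof}

\end{document}
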